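\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\l}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\cC}{\mathcal C}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bN}{\mathbb N}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}

\begin{document}

\title[Binormal flow of curves of finite total curvature]
{On the well-posedness of the binormal flow for closed curves of finite total curvature}
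\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the binormal flow (vortex filament equation)
\[
  \g_t=\g_x\wedge\g_{xx},\qquad |\g_x|=1,
\]
for closed curves in $\bR^3$ of \textbf{finite total curvature} without cusps. Total curvature is critical for the scaling of the equation, and the curves may have corners. We prove that the smooth flow has a unique continuous extension to this class, for all times and without any smallness assumption. The extension preserves length and satisfies the weak formulation of Jerrard and Smets.

The proof starts from the sine-type property of the characteristic determinant of a Dirac system with a summable potential. We show that this property persists when curvature concentrates at corners, and that it alone controls the time evolution.

As an application we establish the Talbot effect for closed polygons with commensurable sides. At rational times the curve is again a polygon, and at irrational times its total curvature is infinite. For regular polygons we confirm the number of sides and the angles predicted by de la Hoz and Vega.
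\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The binormal flow of a space curve,
\begin{equation}\label{eq:BF}
  \g_t=\g_x\wedge\g_{xx},\qquad |\g_x|=1,
\end{equation}
was derived by Da Rios~\cite{DaR} in 1906 as a model of a thin vortex filament in an ideal fluid. The unit tangent $S=\g_x$ solves the Schr\"odinger map equation $S_t=S\wedge S_{xx}$. Hasimoto~\cite{Has} showed that curvature and torsion combine into a solution of the focusing cubic Schr\"odinger equation (NLS), and Takhtajan~\cite{Tak} found a Lax pair for $S$. A smooth curve with periodic tangent generates a unique smooth solution for all $t\in\bR$, see~\cite{ZGT,RRS}.

For rough closed curves much less is known. Bourgain's $L^2$ theory of periodic NLS~\cite{Bou} corresponds to square summable curvature. The renormalized NLS is well-posed when the Fourier coefficients of the data belong to $\ell^r$ with $r<\infty$, see~\cite{GH,OW}. These results stop short of the scaling $\g\mapsto c^{-1}\g(cx,c^2t)$, which preserves the \emph{total curvature}. A summable curvature need not give coefficients in any such $\ell^r$, and a corner never does.

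Jerrard and Smets~\cite{JS15} constructed global generalized solutions, in a class of varifolds, for arbitrary closed Lipschitz curves. They proved uniqueness as long as a smooth solution without self-intersections exists, and in~\cite{JS12} they proved stability of regular solutions modulo shifts of the parameter. Their results give no uniqueness for data with corners.

Corners have been treated on infinite curves. Guti\'errez, Rivas and Vega~\cite{GRV} described the self-similar solutions with one corner. Banica and Vega~\cite{BV} solved the problem for polygonal lines with corners at integer points and angles decaying at infinity. Bravin and Vega~\cite{BrV} obtained further results for NLS with sums of Dirac masses.

Closed polygons fall outside this theory. Simulations in~\cite{JS15} showed that a square repeatedly turns into other polygons. De la Hoz and Vega~\cite{dHV} explained this for all regular polygons. \emph{Assuming uniqueness}, they derived formally that at rational times the curve is a skew polygon governed by a Gauss sum; see also~\cite{dHKV,CdH}. To the best of our knowledge, it has remained open whether a closed polygon has a well-defined evolution at all.

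In this paper we solve this problem for all curves of finite total curvature without cusps. By scaling we take the length to be $1$. A \emph{periodic curve} is a Lipschitz map $\g:\bR\to\bR^3$ whose derivative $S$ is $1$-periodic, with $|S|=1$ a.e. It is \emph{closed} if $\g(1)=\g(0)$. If $S$ has locally bounded variation, let $\kappa$ be its variation measure with respect to the angular distance on $\bS^2$. Thus $d\kappa=|S'|\,dx$ for a smooth curve, and in general
\[
  \vartheta(x):=\kappa(\{x\})=\angle\bigl(S(x-),S(x+)\bigr)
\]
is the exterior angle at $x$. The point $x$ is a \emph{corner} if $\vartheta(x)>0$ and a \emph{cusp} if $\vartheta(x)=\pi$. The total curvature is $K(\g):=\kappa([0,1))$, see~\cite{Mil,Sul}.

Let $\cC$ be the class of periodic curves of finite total curvature without cusps. For $\delta>0$ and $0<\omega<\pi$, let $\cC(\delta,\omega)$ consist of those curves for which $\kappa(J)\le\omega$ on every interval $J$ of length $\delta$. We say that $\g_n\to\g$ \emph{strictly} if $\g_n\to\g$ uniformly on $[0,1]$ and $K(\g_n)\to K(\g)$. Our main result is the following.

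\begin{theorem}\label{th:main}
For every $\g^0\in\cC$ there is a unique continuous map $\g:\bR^2\to\bR^3$ with $\g(\cdot,0)=\g^0$ such that the smooth solutions $\g_n$ of~\eqref{eq:BF} converge to $\g$ locally uniformly whenever their initial curves $\g_n^0$ converge strictly to $\g^0$. This solution has the following properties.

\textbf{(i)} Every $\g(\cdot,t)$ is a periodic curve, closed if $\g^0$ is closed, and
\begin{equation}\label{eq:holder}
  |\g(x,t)-\g(x,s)|\le C(\g^0)\,|t-s|^{1/2},\qquad |t-s|\le1.
\end{equation}

\textbf{(ii)} If $\g_n^0\in\cC$ and $\g_n^0\to\g^0$ strictly, then $\g_n\to\g$ locally uniformly, and $\partial_x\g_n(\cdot,t)\to\partial_x\g(\cdot,t)$ in $L^2[0,1]$ locally uniformly in $t$.

\textbf{(iii)} If $\g^0$ is closed, then $\g$ satisfies the weak formulation of~\cite{JS15}: for every smooth vector field $X$ on $\bR^3$,
\begin{equation}\label{eq:weak}
  \frac{d}{dt}\int_0^1X(\g)\cdot\g_x\,dx
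  =-\int_0^1\g_x\cdot\bigl(D(\curl X)(\g)\,\g_x\bigr)\,dx .
\end{equation}

\textbf{(iv)} If $\g(\cdot,s)\in\cC$, then the solution starting from this curve is $\g(\cdot,s+\cdot)$. Moreover, the product $\prod_{x\in[0,1)}\cos(\vartheta(x)/2)$ is the same for $\g(\cdot,s)$ and $\g^0$.

\textbf{(v)} If smooth curves $\g_n^0$ lie in a fixed class $\cC(\delta,\omega)$ and converge to $\g^0$ only uniformly on $[0,1]$, then $\g_n(x+v_nt,t)\to\g(x,t)$ locally uniformly for some bounded real sequence $\{v_n\}$.
\end{theorem}

Well-posedness is thus understood as unique continuous extension of the smooth flow, as is customary for integrable equations at low regularity~\cite{KT}. We do not claim uniqueness among all solutions of~\eqref{eq:weak}, and we do not treat cusps.

For polygons the theorem leads to the following dichotomy.

\begin{theorem}\label{th:talbot}
Let $\g^0\in\cC$ be a polygon with at least one corner, and let all its corners lie in $N^{-1}\bZ$ for some $N\in\bN$.

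\textbf{(i)} If $4\pi Nt=a/b$ with $a\in\bZ$ and $b\in\bN$, then $\g(\cdot,t)$ is a polygon without cusps whose corners lie in a translate of $(Nb)^{-1}\bZ$.

\textbf{(ii)} If $\pi t$ is irrational, then $\g(\cdot,t)$ has infinite total curvature.
\end{theorem}

The \emph{torsion angle} of a side of a polygon is the angle of the rotation about this side that takes the binormal at its initial point to the binormal at its end point.

\begin{theorem}\label{th:regular}
Let $\g^0$ be the regular planar $N$-gon of length $1$, $N\ge3$, and let $4\pi N^2t=a/b$ in lowest terms, $b\in\bN$. Then $\g(\cdot,t)$ is a closed polygon with exactly $Nb$ sides of equal length. Its exterior angles are all equal to the number $\vartheta\in(0,\pi)$ given by
\begin{equation}\label{eq:angle}
  \cos(\vartheta/2)=\cos^{1/b}(\pi/N),
\end{equation}
and its consecutive torsion angles satisfy
\begin{equation}\label{eq:torsion}
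  \tau_{j+a}\equiv\tau_j+2\pi/b,\qquad \tau_{j+b}\equiv\tau_j \pmod{2\pi}.
\end{equation}
For $b=1$ the curve is again a regular planar $N$-gon.
\end{theorem}

In~\cite{dHV} the length is $2\pi$ and the times are $2\pi m/(N^2n)$ with $m,n$ coprime. This corresponds to $a/b=2m/n$, so there are $Nn$ sides for odd $n$ and $Nn/2$ sides for even $n$, as predicted there. Relations~\eqref{eq:torsion} express the quadratic phase of the Gauss sum.

The starting point of the proof is an idea of Lunyov and Malamud~\cite{LM}. Working with $2\times2$ Dirac type systems, they proved estimates for smooth potentials that involve only the $L^1$ norm, and passed to the limit. In this way they constructed transformation operators for summable potentials and showed that the characteristic determinant of a regular problem is a \emph{sine-type function}. (For the Dirac case see also Savchuk and Shkalikov~\cite{SS}.) For the Dirac system attached to a curve, the $L^1$ norm of the potential is half the total curvature.

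The total curvature is not conserved, by Theorem~\ref{th:talbot}(ii), but the determinant is. We prove that its sine-type bounds are uniform on $\cC(\delta,\omega)$. We then show that these bounds control a matrix which transforms an explicit evolution into the true one. The latter estimate, Theorem~\ref{th:W}, is the main new step. It follows from a maximum principle and uses no bound on the curvature at times $t\ne0$.

Section~\ref{sec:sine} is devoted to the determinant and Section~\ref{sec:W} to the transformation matrix. Theorem~\ref{th:main} is proved in Section~\ref{sec:wp}, and Theorems~\ref{th:talbot} and~\ref{th:regular} in Section~\ref{sec:poly}.

\medskip
\textbf{Notation.} We always write $\l=\xi+i\eta$, and put $\bH_h:=\{\l:\eta\ge h\}$. The symbol $\|\cdot\|$ stands for the operator norm in $\bC^2$. Recall that $\|A^{-1}\|=\|A\|$ if $\det A=1$.

A vector $v\in\bR^3$ is identified with the Hermitian matrix $v_1\sigma_1+v_2\sigma_2+v_3\sigma_3$, where $\sigma_j$ are the Pauli matrices. Then $\|v\|=|v|$ and $vw=(v\cdot w)I+i\,v\wedge w$. If $|v|=1$, conjugation by $e^{-i\alpha v/2}$ is the rotation about $v$ through the angle $\alpha$.

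The \emph{direction} of $\psi\in\bC^2\setminus\{0\}$ is the vector $\nu\in\bS^2$ defined by $\langle v\psi,\psi\rangle=|\psi|^2\,v\cdot\nu$ for all $v\in\bR^3$. This identifies the complex projective line with $\bS^2$.

\section{Sine-type property of the characteristic determinant}\label{sec:sine}

\subsection{The Dirac system of a curve}
With a periodic curve we associate the system
\begin{equation}\label{eq:sys}
  \psi'=-i\l S(x)\psi .
\end{equation}
Let $Y(x,x';\l)$ be its matrix solution with $Y(x',x';\l)=I$. It is entire in $\l$, has determinant $1$, and is unitary for real $\l$. Since the Hermitian part of $-i\l S$ is $\eta S$,
\begin{equation}\label{eq:Y}
  \|Y(x,x';\l)\|\le\exp\Bigl(|\eta|\int_{x'}^x|S|\,ds\Bigr),\qquad x'\le x .
\end{equation}
This holds for any bounded measurable $S$. We put $M:=Y(1,0;\cdot)$ and $\Delta:=\tr M$. If periodic curves converge uniformly on $[0,1]$ to a periodic curve, then their unit tangents converge weakly, hence strongly, in $L^2[0,1]$. Therefore their matrices $Y$ converge locally uniformly.

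A nonzero solution of~\eqref{eq:sys} is called \emph{dominant} if $\psi(x+1)=\rho\psi(x)$ with $|\rho|>1$. If it exists, it is unique up to a factor, and we denote its direction by $\nu(x,\l)$.

\begin{definition}\label{def:p}
Let $P\ge0$ and $h\ge P+1$. A function $p$, holomorphic on $\bH_h$, is a \textbf{quasimomentum of class $(h,P)$} of the curve if, for some $\varphi\in\bR$,
\[
  \Delta(\l)=2\cos(p(\l)-\varphi),\quad |p(\l)-\l|\le P\quad(\l\in\bH_h),
  \qquad \lim_{\eta\to+\infty}\Re p(i\eta)=0 .
\]
\end{definition}

In this case $|\Delta(\l)|\asymp e^{\eta}$ on $\bH_h$, which is the sine-type property. The larger eigenvalue of $M$ is $\rho=e^{-i(p-\varphi)}$, and
\begin{equation}\label{eq:rho}
  |\rho|=e^{\Im p}\ge e^{\eta-P}\ge e .
\end{equation}
The function $\rho$ determines $p$ up to a real constant, which is fixed by the last condition in the definition. Hence \emph{$p$ depends only on $\Delta$}. By~\eqref{eq:Y} and~\eqref{eq:rho}, the spectral projections of $M$ satisfy
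\begin{equation}\label{eq:Pi}
  \Pi^+=\frac{M-\rho^{-1}I}{\rho-\rho^{-1}},\qquad \Pi^-=I-\Pi^+,\qquad
  \|\Pi^\pm\|\le2e^{P}\quad\text{on }\bH_h .
\end{equation}

Now let the curve be smooth. Solve $g'=\frac12S'Sg$ with $g(0)\in SU(2)$ and $g(0)\sigma_3g(0)^{-1}=S(0)$. Then $g\in SU(2)$ and $S=g\sigma_3g^{-1}$. Since $g(\cdot+1)$ solves the same equation, $g(x+1)=g(x)e^{i\varphi\sigma_3}$ with a real constant $\varphi$. Define $q$ by
\[
  g^{-1}S'g=-2\begin{pmatrix}0&\bar q\\ q&0\end{pmatrix},\qquad\text{so that}\quad
  |q|=\tfrac12|S'|,\quad q(x+1)=e^{2i\varphi}q(x).
\]
The substitution $\psi=gy$ turns~\eqref{eq:sys} into the Dirac system
\begin{equation}\label{eq:dirac}
  y_1'=-i\l y_1-\bar qy_2,\qquad y_2'=i\l y_2+qy_1 .
\end{equation}
The ratio $f=y_2/y_1$ satisfies
\begin{equation}\label{eq:ricc}
  f'=2i\l f+q+\bar qf^2,\qquad y_1'/y_1=-i\l-\bar qf,\qquad |f|=\tan(\alpha/2),
\end{equation}
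where $\alpha$ is the angle between $S$ and the direction $\nu$ of $\psi$. If $f$ is finite everywhere and $f(x+1)=e^{2i\varphi}f(x)$, then $\psi(x+1)=e^{-i(p-\varphi)}\psi(x)$ with
\begin{equation}\label{eq:p}
  p=\l-i\int_0^1\bar qf\,dx
   =\l+\frac i2\int_0^1\frac{\nu\cdot(S'+i\,S\wedge S')}{1+S\cdot\nu}\,dx .
\end{equation}
The second equality follows from the identities $\langle(I+S)S'\psi,\psi\rangle=-4\bar qy_2\bar y_1$ and $\langle(I+S)\psi,\psi\rangle=2|y_1|^2$.

\begin{lemma}\label{lem:smooth}
Let the curve be smooth and put $A:=\|q\|_\infty+\|q'\|_\infty$. For $\eta\ge1$ and $|\l|>A^2$ there is a dominant solution, and it satisfies $|f|\le A/|\l|$ and $|\nu-S|\le2A/|\l|$. If the curve has a quasimomentum $p$ of class $(h,P)$, then $p(\l)=\l+O(1/\l)$ on $\bH_h$.
\end{lemma}

\begin{proof}
On continuous functions with $f(x+1)=e^{2i\varphi}f(x)$ consider the map
\[
  f\mapsto\int_{-\infty}^xe^{2i\l(x-s)}(q+\bar qf^2)(s)\,ds .
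\]
Integration by parts bounds the term containing $q$ alone by $A/(2|\l|)$. Hence for $|\l|>A^2$ the map is a contraction of the ball $\|f\|_\infty\le A/|\l|$. Its fixed point solves the Riccati equation in~\eqref{eq:ricc}. The number~\eqref{eq:p} differs from $\l$ by at most $A^2/|\l|<1$, so the corresponding solution is dominant. Also $|\nu-S|=2\sin(\alpha/2)\le2|f|$.

On the connected set $\bH_h\cap\{|\l|>A^2\}$, the function~\eqref{eq:p} and the quasimomentum are continuous and give the same $\rho$ up to a constant unimodular factor. So they differ by a real constant, which vanishes by the normalization in Definition~\ref{def:p}.
\end{proof}

\subsection{A uniform estimate}

\begin{proposition}\label{prop:sine}
Let $\delta>0$ and $0<\omega<\pi$. Put $\omega_1:=(\omega+\pi)/2$ and $\mu:=2\omega_1^{-1}\sin\omega_1$. There are $h$ and $P$, depending only on $\delta$ and $\omega$, such that every smooth curve in $\cC(\delta,\omega)$ has a quasimomentum of class $(h,P)$. It is given by~\eqref{eq:p} with the dominant solution, and
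\begin{equation}\label{eq:w}
  \angle\bigl(S(x),\nu(x,\l)\bigr)\le w(x):=\int_{-\infty}^xe^{-\mu\eta(x-s)}\,d\kappa(s)<\omega_1,
  \qquad\l\in\bH_h .
\end{equation}
\end{proposition}

\begin{proof}
Put $P:=\frac12\omega(1+\delta^{-1})\tan(\omega_1/2)$. Choose $h\ge P+1$ so large that $\omega<\omega_1(1-e^{-\mu h\delta})$. Splitting the integral in~\eqref{eq:w} into pieces of length $\delta$ gives $\max w<\omega_1$ for $\eta\ge h$. The function $w$ is periodic and $w'=-\mu\eta w+|S'|$.

Let $\psi$ be any nonzero solution of~\eqref{eq:sys}. By~\eqref{eq:ricc} we have $|f|'\le-2\eta|f|+|q|(1+|f|^2)$. Hence, as long as $\alpha\le\omega_1$,
\[
  \alpha'\le-2\eta\sin\alpha+|S'|\le-\mu\eta\,\alpha+|S'|\qquad\text{a.e.}
\]
It follows that $\alpha(0)\le w(0)$ implies $\alpha(x)\le w(x)$ for all $x\ge0$. Therefore $M$, acting on directions, maps the closed cap $\{\nu:\angle(\nu,S(0))\le w(0)\}$ into itself. By Brouwer's theorem it has a fixed point there.

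The corresponding solution has a periodic direction and satisfies $\alpha\le w$, so $|f|\le\tan(\omega_1/2)$. Since $\int_0^1|q|=\frac12K(\g)\le\frac12\omega(1+\delta^{-1})$, formula~\eqref{eq:p} gives $|p-\l|\le P$. Thus $\Im p\ge1$ and the solution is dominant. The eigenvalue $\rho$ is simple, so $f$ and $p$ are holomorphic in $\l$. Finally, $p(i\eta)-i\eta\to0$ by the bound for $f$ in Lemma~\ref{lem:smooth}.
\end{proof}

\subsection{Curves with corners}

\begin{lemma}\label{lem:approx}
Let $\g\in\cC$.

\textbf{(i)} The curve $\g$ is a strict limit of smooth periodic curves, which can be taken closed if $\g$ is closed.

\textbf{(ii)} Let smooth curves $\g_n$ converge strictly to $\g$. Then $\kappa_n\to\kappa$ weakly on $\bR/\bZ$, and $S_n(x)\to S(x)$ whenever $x$ is not a corner. Moreover, all but finitely many $\g_n$ lie in one class $\cC(\delta,\omega)$.
\end{lemma}

\begin{proof}
The variation over an open interval is lower semicontinuous under $L^2$ convergence. Also, since the largest atom of $\kappa$ is less than $\pi$, there are $\delta>0$ and $\omega<\pi$ such that $\kappa(J)<\omega$ for all closed intervals $J$ of length $2\delta$.

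\textbf{(i)} A polygon inscribed in an arc has total curvature at most that of the arc~\cite{Mil,Sul}. Hence for large $n$ the periodic polygon with vertices $\g(j/n)$ has no cusps, and its total curvature per period is at most $K(\g)$. Its length per period tends to $1$. Round each corner by a very short smooth convex planar arc, which does not change the total curvature. Then rescale to length $1$ and parametrize by arc length. The resulting curves converge to $\g$ uniformly on $[0,1]$, and strictly by lower semicontinuity.

\textbf{(ii)} Lower semicontinuity on open sets and convergence of the total masses give $\kappa_n\to\kappa$ weakly. So $\limsup\kappa_n(J)\le\kappa(J)$ for closed intervals $J$. Applied to finitely many intervals of length $2\delta$, this gives the last assertion. Applied to a short interval around a point $x$ that is not a corner, it shows that $S_n$ has small oscillation there for large $n$. Together with $L^2$ convergence this gives $S_n(x)\to S(x)$.
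\end{proof}

\begin{proposition}\label{prop:corner}
Every $\g\in\cC$ has a quasimomentum $p$, and
\begin{equation}\label{eq:corner}
  \lim_{\eta\to+\infty}\bigl(p(i\eta)-i\eta\bigr)=i\sum_{x\in[0,1)}\log\cos\frac{\vartheta(x)}2 .
\end{equation}
If smooth curves $\g_n$ converge strictly to $\g$, then $p_n\to p$ on some half-plane $\bH_h$.
\end{proposition}

\begin{proof}
Let smooth $\g_n$ converge strictly to $\g$. By Lemma~\ref{lem:approx} we may assume that Proposition~\ref{prop:sine} applies to all of them with the same constants. Fix $\l\in\bH_h$. Since $M_n\to M$ and $|\rho_n|\ge e$, the limit curve has a dominant solution. Its direction $\nu$ is continuous, and $\nu_n\to\nu$ uniformly in $x$.

\emph{Step 1: filling in the corners.} Choose a point $x_0$ that is not a corner. For $x\ge x_0$ put $\ell_n(x):=x-x_0+\kappa_n([x_0,x])$, and define $\ell(x)$ in the same way from $\kappa$. Let $X_n$ be the inverse of $\ell_n$ and let $\Sigma_n:=S_n\circ X_n$. Both maps are $1$-Lipschitz, the latter with respect to the angular distance.

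We have $\ell_n(x)\to\ell(x)$ off the corners. Hence $X_n$ converges locally uniformly to the generalized inverse $X$ of $\ell$. For each corner $x$, the function $X$ equals $x$ on the interval $J_x:=[\ell(x-),\ell(x+)]$ of length $\vartheta(x)$.

Any locally uniform limit $\Sigma$ of a subsequence of $\Sigma_n$ satisfies $\Sigma(\ell(x))=S(x)$ off the corners. On $J_x$ it is a $1$-Lipschitz path between the points $S(x\pm)$, which are at distance $\vartheta(x)<\pi$. So it is the unique minimizing geodesic there, traversed at unit speed. Thus $\Sigma$ does not depend on the subsequence. Consequently $\Sigma_n\to\Sigma$ locally uniformly, and $\Sigma_n'\to\Sigma'$ weakly-$*$ in $L^\infty$.

Substitute $x=X_n(s)$ in~\eqref{eq:p}. The denominators are at least $1+\cos\omega_1$ by~\eqref{eq:w}, so
\begin{equation}\label{eq:plim}
  p_n(\l)\to p(\l):=\l+\frac i2\int_0^{1+K(\g)}
  \frac{\nu(X(s),\l)\cdot(\Sigma'+i\,\Sigma\wedge\Sigma')}{1+\Sigma\cdot\nu(X(s),\l)}\,ds .
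\end{equation}
The function $p$ is continuous on $\bH_h$ and $|p-\l|\le P$. Along a subsequence $e^{i\varphi_n}\to e^{i\varphi}$, so $e^{-i(p-\varphi)}=\rho$. Hence $p$ is holomorphic and $\Delta=2\cos(p-\varphi)$.

\emph{Step 2: the limit along the imaginary axis.} Pass to the limit in~\eqref{eq:w} at a point $x'$ that is not a corner, and then let $x'\uparrow x$. This gives, for every $x$,
\[
  \angle\bigl(S(x-),\nu(x,i\eta)\bigr)\le\int_{(-\infty,x)}e^{-\mu\eta(x-s)}\,d\kappa(s)\to0
  \qquad\text{as}\quad\eta\to+\infty .
\]
Outside the intervals $J_x$ we therefore have $\nu(X(s),i\eta)\to\Sigma(s)$, and the integrand in~\eqref{eq:plim} tends to zero a.e. On $J_x$ the limit $S(x-)$ is the initial point of the geodesic. So the integrand tends to $-\sin r/(1+\cos r)$, where $r=s-\ell(x-)$. Since
\[
  -\frac12\int_0^\vartheta\frac{\sin r}{1+\cos r}\,dr=\log\cos\frac\vartheta2,
\]
dominated convergence gives~\eqref{eq:corner}. In particular $\Re p(i\eta)\to0$, so $p$ is the quasimomentum of $\g$.
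\end{proof}

\begin{remark}
Up to a nonzero factor, $2-\Delta$ is the characteristic determinant of~\eqref{eq:dirac} with the regular boundary conditions $y(1)=e^{-i\varphi\sigma_3}y(0)$. For summable $q$ it is shown in~\cite[Section 4]{LM} that
\[
  \Delta(\l)=2\cos(\l-\varphi)+\int_{-1}^1k(s)e^{i\l s}\,ds,\qquad k\in L^1[-1,1],
\]
and the sine-type property comes from the two nonzero atoms at $s=\pm1$. This representation alone gives no uniform bounds when $q$ concentrates, which is why we argued directly. Formula~\eqref{eq:corner} shows that a corner multiplies the modulus of the leading coefficient by $\cos(\vartheta/2)$. The restriction $\omega<\pi$ is a local form of the condition $\|q\|_{L^1}<\pi/2$ of Klaus and Shaw~\cite{KS}.
\end{remark}

\section{Transformation matrix for smooth solutions}\label{sec:W}

Let $\g$ be a smooth solution of~\eqref{eq:BF} with periodic tangent $S$. Consider the Lax pair~\cite{Tak}
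\begin{equation}\label{eq:lax}
  F_x=-i\l SF,\qquad F_t=\bigl(-i\l\,S\wedge S_x+2i\l^2S\bigr)F,\qquad F(0,0;\l)=I .
\end{equation}
The two equations are compatible because $S_t=(S\wedge S_x)_x$ and $[S,S\wedge S_x]=-2iS_x$. The solution $F(x,t;\l)$ is entire in $\l$ of order at most $2$. It has determinant $1$ and is unitary for real $\l$, so that $\|F(x,t;\bar\l)\|=\|F(x,t;\l)\|$. Differentiation of~\eqref{eq:lax} at $\l=0$ gives Sym's formula~\cite{Sym}:
\begin{equation}\label{eq:sym}
  F(x,t;0)=I,\qquad \g(x,t)=\g(0,0)+i\,\partial_\l F(x,t;0).
\end{equation}
Let $M$ and $\Delta$ refer to the initial curve. By periodicity of the coefficients in~\eqref{eq:lax},
\begin{equation}\label{eq:per}
  F(x+1,t;\l)=F(x,t;\l)M(\l).
\end{equation}
So the matrix $Y(x+1,x;\l)$ of the curve $\g(\cdot,t)$ equals $FMF^{-1}$. In particular, $\Delta$ is conserved, and so is the quasimomentum.

For any initial curve with a quasimomentum $p$ of class $(h,P)$ we put, on $\bH_h$,
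\begin{equation}\label{eq:E}
  \Theta(x,t;\l):=xp(\l)-2tp(\l)^2,\qquad
  E(x,t;\l):=e^{-i\Theta}\,\Pi^++e^{i\Theta}\,\Pi^- .
\end{equation}
For a straight line $F=E$. In general we call $W:=FE^{-1}$ the \emph{transformation matrix}. Its boundedness in a half-plane plays the role of the triangularity of the transformation operators in~\cite{LM}.

\begin{theorem}\label{th:W}
Let the initial curve of a smooth solution have a quasimomentum of class $(h,P)$. Then there is a constant $C$, depending only on $h$ and $P$, such that
\begin{equation}\label{eq:W}
  \log\|W(x,t;\l)\|\le C(1+|t|),\qquad x,t\in\bR,\quad\l\in\bH_h .
\end{equation}
\end{theorem}

\begin{proof}
Except in Step 2, all constants depend only on $h$ and $P$.

\emph{Step 1: reduction to a scalar function.} Let $u^\pm$ be unit vectors in the ranges of $\Pi^\pm$, and let $\psi^\pm:=Fu^\pm$. These are eigenvectors of $FMF^{-1}$. This matrix has norm at most $e^\eta$ by~\eqref{eq:Y}, so its spectral projections also obey~\eqref{eq:Pi}. Their norm is $|\psi^+||\psi^-|/|\det(\psi^+,\psi^-)|$, and $\det(\psi^+,\psi^-)=\det(u^+,u^-)$. Hence
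\[
  \bigl|\log|\psi^+|+\log|\psi^-|\bigr|\le C .
\]
Put $\beta(x,t;\l):=\log|\psi^+|-\Im\Theta$. We have $Wu^\pm=e^{\pm i\Theta}\psi^\pm$. Also, by~\eqref{eq:Pi}, the norm of any matrix $B$ is comparable to $\max|Bu^\pm|$. Therefore
\begin{equation}\label{eq:beta}
  \bigl|\log\|W\|-|\beta|\bigr|\le C,\qquad
  \bigl|\log\|F\|-|\beta+\Im\Theta|\bigr|\le C .
\end{equation}
By~\eqref{eq:rho} and~\eqref{eq:per}, $\beta$ is $1$-periodic in $x$. For $0\le s\le1$, inequality~\eqref{eq:Y} gives $\beta(x+s,t;\l)-\beta(x,t;\l)\le s(\eta-\Im p)\le P$. Thus
\begin{equation}\label{eq:osc}
  |\beta(x,t;\l)-\beta(x',t;\l)|\le P,\qquad x,x'\in\bR .
\end{equation}

\emph{Step 2: a bound depending on the solution.} For each $t$ the function $\psi^+(\cdot,t)$ is the dominant solution of the curve $\g(\cdot,t)$. Let $\nu$ be its direction. By~\eqref{eq:lax},
\[
  \partial_t\log|\psi^+|=\eta\,(S\wedge S_x)\cdot\nu-4\xi\eta\,S\cdot\nu .
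\]
Lemma~\ref{lem:smooth} gives $|\nu-S|=O(1/|\l|)$ on $\bH_h$, locally uniformly in $t$. Hence $(S\wedge S_x)\cdot\nu=O(1/|\l|)$ and $1-S\cdot\nu=O(1/|\l|^2)$. So the right-hand side equals $-4\xi\eta+O(1)$. By the same lemma $p^2=\l^2+O(1)$, so also $\partial_t\Im\Theta=-4\xi\eta+O(1)$. Since $\beta(0,0;\l)=0$, we conclude that for fixed $t$
\[
  m:=\sup_{\l\in\bH_h}\log\|W(0,t;\l)\|<\infty .
\]
As $W(0,t;\cdot)$ is bounded and holomorphic, $m$ equals the supremum over the line $\eta=h$.

\emph{Step 3: the uniform bound.} Fix $\l_0=\xi_0+ih$ and take $x=4t\xi_0$. Then $\Im\Theta=4t\,(\xi_0-\Re p)\Im p$, and hence
\begin{equation}\label{eq:ImTheta}
  |\Im\Theta(x,t;\l)|\le C|t|\,(1+|\xi-\xi_0|),\qquad h\le\eta\le2h .
\end{equation}
The function $U(\l):=\log\|F(x,t;\l)\|$ is subharmonic, grows at most polynomially, and vanishes on $\bR$. On the line $\eta=2h$, relations~\eqref{eq:beta}--\eqref{eq:ImTheta} give
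\[
  U\le m+C+C|t|\,(1+|\xi-\xi_0|).
\]
The harmonic measure of this line in the strip $0<\eta<2h$, seen from $\l_0$, has density $\bigl(4h\cosh\frac{\pi(\xi-\xi_0)}{2h}\bigr)^{-1}$ and total mass $\frac12$. Therefore
\[
  U(\l_0)\le\tfrac12m+C(1+|t|).
\]
Using~\eqref{eq:beta}--\eqref{eq:ImTheta} once more, now at $\l_0$, we obtain
\[
  \log\|W(0,t;\l_0)\|\le|\beta(x,t;\l_0)|+C\le U(\l_0)+C(1+|t|)\le\tfrac12m+C(1+|t|).
\]
Taking the supremum over $\xi_0$ gives $m\le\frac12m+C(1+|t|)$. Since $m$ is finite, $m\le2C(1+|t|)$. By~\eqref{eq:beta} and~\eqref{eq:osc} this implies~\eqref{eq:W} for all $x$.
\end{proof}

\begin{corollary}\label{cor:growth}
Under the assumptions of Theorem~\ref{th:W}, for all $\l\in\bC$,
\begin{equation}\label{eq:growth}
  \log\|F(x,t;\l)\|\le C\bigl(1+|x|(1+|\l|)+|t|(1+|\l|)^2\bigr).
\end{equation}
Moreover, \eqref{eq:holder} holds. The constants depend only on $h$ and $P$.
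\end{corollary}

\begin{proof}
For $\eta\ge h$, estimate~\eqref{eq:growth} follows from $F=WE$ and~\eqref{eq:Pi}. For $\eta\le-h$ it follows by symmetry. In the strip $|\eta|<h$ we bound the subharmonic function $\log\|F\|$ by the Poisson integral of its boundary values.

If $0<|t|\le1$, then $\|F(0,t;\l)\|\le C$ on the circle $|\l|=|t|^{-1/2}$. Cauchy's inequality and~\eqref{eq:sym} give $|\g(0,t)-\g(0,0)|\le C|t|^{1/2}$. This applies equally to the solution $\g(x+\cdot,s+\cdot)$, which has the same $\Delta$ and hence the same quasimomentum.
\end{proof}

\section{Well-posedness of the flow}\label{sec:wp}

\subsection{Auxiliary results}
We call an entire $2\times2$ matrix function \emph{admissible} if it has finite order, has determinant $1$, and is unitary on $\bR$.

\begin{lemma}\label{lem:liouville}
If $F_1$ and $F_2$ are admissible and $F_1F_2^{-1}$ is bounded on some $\bH_h$, then $F_1F_2^{-1}$ is constant.
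\end{lemma}

\begin{proof}
The function $G=F_1F_2^{-1}$ is admissible, so $G(\bar\l)^*=G(\l)^{-1}$. Hence $G$ is bounded for $|\eta|\ge h$. By the Phragm\'en--Lindel\"of principle it is bounded in the strip $|\eta|\le h$ as well. It remains to apply Liouville's theorem.
\end{proof}

Note that adding a real constant to $\Theta$ multiplies $E$ by a matrix function that is bounded on $\bH_h$, by~\eqref{eq:Pi}. Note also that for real $c$
\begin{equation}\label{eq:galilei}
  x(p+c)-2t(p+c)^2=(x-4ct)p-2tp^2+(cx-2c^2t).
\end{equation}

\begin{proposition}\label{prop:F}
Let $\g^0\in\cC$, and define $E$ by~\eqref{eq:E} with the quasimomentum of $\g^0$.

\textbf{(i)} For every $(x,t)$ there is exactly one admissible function $F(x,t;\cdot)$ such that $F(x,t;0)=I$ and $F(x,t;\cdot)E(x,t;\cdot)^{-1}$ is bounded on some $\bH_h$.

\textbf{(ii)} Let smooth curves $\g_n^0\in\cC(\delta,\omega)$ converge to $\g^0$ uniformly on $[0,1]$, and let $F_n$ be the corresponding solutions of~\eqref{eq:lax}. There is a bounded real sequence $\{c_n\}$ such that
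\[
  F_n(x+4c_nt,t;\l)\to F(x,t;\l)\quad\text{locally uniformly on }\bR^2\times\bC .
\]
If the convergence $\g_n^0\to\g^0$ is strict, one can take $c_n=0$.
\end{proposition}

\begin{proof}
Uniqueness in (i) follows from Lemma~\ref{lem:liouville}. Take a sequence as in (ii), which exists by Lemma~\ref{lem:approx}. By Propositions~\ref{prop:sine} and~\ref{prop:corner}, the quasimomenta $p_n$ and $p$ belong to a common class $(h,P)$.

Since $M_n\to M$, we have $\rho_n\to\rho$ and $\Pi_n^\pm\to\Pi^\pm$ locally uniformly on $\bH_h$. The numbers $c_n:=\Re(p_n-p)(ih)$ are bounded. From $e^{-i(p_n-p)}=e^{i(\varphi-\varphi_n)}\rho_n/\rho$ we get $p_n-c_n\to p$ on $\bH_h$. If the convergence is strict, then $c_n\to0$ by Proposition~\ref{prop:corner}, and we replace $c_n$ by $0$.

Let $(x_n,t_n)\to(x,t)$. By~\eqref{eq:growth} the functions $F_n(x_n+4c_nt_n,t_n;\cdot)$ form a normal family. Each of its limit points $F$ is admissible and equals $I$ at $\l=0$. By~\eqref{eq:galilei},
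\[
  \Theta_n(x_n+4c_nt_n,t_n;\l)=x_n(p_n-c_n)-2t_n(p_n-c_n)^2+r_n,\qquad r_n\in\bR .
\]
Hence Theorem~\ref{th:W} shows that $FE(x,t;\cdot)^{-1}$ is bounded on $\bH_h$. This proves existence in (i). By uniqueness, the whole sequence converges to $F(x,t;\cdot)$. Since the convergent sequence $(x_n,t_n)$ was arbitrary, $F$ is continuous and the convergence is locally uniform.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{th:main}]
With $F$ from Proposition~\ref{prop:F}, put
\begin{equation}\label{eq:sol}
  \g(x,t):=\g^0(0)+i\,\partial_\l F(x,t;0).
\end{equation}
By~\eqref{eq:sym}, Lemma~\ref{lem:approx}(ii) and Proposition~\ref{prop:F}(ii), smooth solutions with strictly convergent data converge to $\g$ locally uniformly. Such solutions exist by Lemma~\ref{lem:approx}(i), so this property determines $\g$. Proposition~\ref{prop:F}(ii) also gives assertion \textbf{(v)}, with $v_n=4c_n$. Below, $\g_n$ denotes smooth solutions with strictly convergent data.

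\textbf{(i)} Estimate~\eqref{eq:holder} follows from Corollary~\ref{cor:growth}. The vector $\g_n(x+1,t)-\g_n(x,t)$ does not depend on $(x,t)$, and the same is then true for $\g$. It remains to show that $S:=\g_x$ has unit length.

For fixed $t$ we have $S_n(\cdot,t)\to S(\cdot,t)$ weakly, so $|S|\le1$. Passing to the limit in the integrated form of $\partial_xF_n=-i\l S_nF_n$, and in~\eqref{eq:per}, we get
\begin{equation}\label{eq:limit}
  F_x=-i\l SF,\qquad F(x+1,t;\l)=F(x,t;\l)M(\l).
\end{equation}
So the matrix $Y(1,0;\l)$ of the coefficient $S(\cdot,t)$ is similar to $M(\l)$. By~\eqref{eq:Y} and~\eqref{eq:rho},
\[
  e^{\eta-P}\le|\rho(i\eta)|\le\exp\Bigl(\eta\int_0^1|S(x,t)|\,dx\Bigr),\qquad\eta\ge h .
\]
Letting $\eta\to\infty$ gives $|S(\cdot,t)|=1$ a.e.

\textbf{(ii)} If $t_n\to t$, then $S_n(\cdot,t_n)$ and $S(\cdot,t_n)$ converge to $S(\cdot,t)$ weakly. All these functions have unit length, so the convergence is strong in $L^2[0,1]$. This proves (ii) for smooth data.

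For general $\g_n^0\in\cC$, choose a smooth curve so close to $\g_n^0$ that the curves, their total curvatures, the solutions on $[-n,n]^2$, and the tangents in $L^2[0,1]$ for $|t|\le n$ all differ by less than $1/n$. These smooth curves converge strictly to $\g^0$, and (ii) follows.

\textbf{(iii)} For a smooth closed solution $\g_t\wedge S=S_x$, and hence
\[
  \frac{d}{dt}\int_0^1X(\g)\cdot S\,dx=\int_0^1\curl X(\g)\cdot(\g_t\wedge S)\,dx
  =\int_0^1\curl X(\g)\cdot S_x\,dx .
\]
Integration by parts gives~\eqref{eq:weak}. Choose the approximating curves closed, integrate~\eqref{eq:weak} in $t$, and pass to the limit using (ii). The right-hand side of~\eqref{eq:weak} is continuous in $t$, so the identity holds for $\g$.

\textbf{(iv)} Put $F_s:=F(0,s;\cdot)$. By~\eqref{eq:limit}, the curve $\g(\cdot,s)$ has the matrix $F_sMF_s^{-1}$ in place of $M$. It thus has the same $\Delta$ and the same quasimomentum as $\g^0$, and the statement about the product follows from~\eqref{eq:corner}.

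Its function~\eqref{eq:E} is $\widetilde E=F_sEF_s^{-1}$. Put $\widetilde F(x,t):=F(x,s+t)F_s^{-1}$. Since $E(x,s+t)=E(x,t)E(0,s)$, the matrix
\[
  \widetilde F(x,t)\widetilde E(x,t)^{-1}=W(x,s+t)\,W(0,s)^{-1}
\]
is bounded on a half-plane. So $\widetilde F$ is the function that Proposition~\ref{prop:F}(i) assigns to $\g(\cdot,s)$. Formula~\eqref{eq:sol} then gives the solution $\g(x,s+t)$.
\end{proof}

\begin{remark}
Characterizing $F$ by its behavior at infinity is the classical uniqueness argument for Baker--Akhiezer functions~\cite{Kri}. A related factorization method was recently used by Kotani, Wang, Xu and Zhang~\cite{KWXZ} to solve NLS with regular non-decaying data. At our level of regularity the exponent must be built from $p(\l)$ instead of $\l$. Indeed, by~\eqref{eq:corner} the function $p^2-\l^2$ is unbounded as soon as there is a corner.
\end{remark}

\section{Application to polygonal curves}\label{sec:poly}

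Throughout this section $\g^0\in\cC$ is a polygon with corners in $N^{-1}\bZ$. The time $t$ is fixed, and $S:=\g_x(\cdot,t)$. The next lemma is a rigorous form of the Galilean symmetry on which the formal argument of~\cite{dHV} rests.

\begin{lemma}\label{lem:sym}
Let $\Lambda\in\pi N\bN$ and $G(x):=F(x,t;\Lambda)\in SU(2)$. Then, for a.e. $x$,
\begin{equation}\label{eq:G}
  G'(x)=-i\Lambda S(x)G(x),\qquad S(x)=G(x)\,S(x-4\Lambda t)\,G(x)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
The matrix $M(\l)$ is a product of $N$ factors $e^{-i\l v/N}$ with $|v|=1$. Hence $M(\l+\Lambda)=\pm M(\l)$, so that $\Pi^\pm$ and $p'=i\rho'/\rho$ are $\Lambda$-periodic. Since $p-\l$ is bounded, $p(\l+\Lambda)=p(\l)+\Lambda$.

By~\eqref{eq:galilei}, the phases $\Theta(x,t;\l+\Lambda)$ and $\Theta(x-4\Lambda t,t;\l)$ differ by a real constant. Therefore $F(x,t;\l+\Lambda)F(x-4\Lambda t,t;\l)^{-1}$ is bounded on a half-plane. By Lemma~\ref{lem:liouville} it equals its value at $\l=0$, that is,
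\[
  F(x,t;\l+\Lambda)=G(x)\,F(x-4\Lambda t,t;\l).
\]
Differentiate in $x$ using~\eqref{eq:limit}, and compare the powers of $\l$.
\end{proof}

\begin{lemma}\label{lem:polygon}
Let $\Lambda>0$, and let a Lipschitz map $G:\bR\to SU(2)$ satisfy $G'=-i\Lambda SG$ and $GS=SG$ a.e. Then $\g(\cdot,t)$ is a polygon without cusps whose corners lie in a translate of $(\pi/\Lambda)\bZ$.
\end{lemma}

\begin{proof}
We first show that if $S$ takes only two opposite values on an interval, then it is constant there. Otherwise there is a subinterval $J=[x',x'']$ of length at most $1$ with $|\int_JS|=|J|-\varepsilon$, where $\varepsilon>0$. The values of $S$ on $J$ commute, so $Y(x'',x';\l)=\exp(-i\l\int_JS)$. By~\eqref{eq:Y} we get $\|Y(x'+1,x';i\eta)\|\le e^{(1-\varepsilon)\eta}$. This matrix is similar to $M(i\eta)$, which contradicts~\eqref{eq:rho} for large $\eta$.

Write $G=v_0I-iv$ with $v_0\in\bR$, $v\in\bR^3$ and $v_0^2+|v|^2=1$. The assumptions give $v\wedge S=0$ and $v'=\Lambda v_0S$. At almost every point of the closed set $Z:=\{v=0\}$ we have both $v'=0$ and $|v'|=\Lambda$. So $Z$ has measure zero.

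On each component of $\bR\setminus Z$ we have $v\wedge v'=0$. Hence $v/|v|$ is constant there, and $S=\pm v/|v|$. By the first paragraph $S$ is constant on the component. Solving the equation for $G$ gives $v=\sin(\Lambda x+\mathrm{const})\,S$, so the component has length $\pi/\Lambda$. As $Z$ has measure zero, it is a translate of $(\pi/\Lambda)\bZ$. Cusps are excluded by the first paragraph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:talbot}]
\textbf{(i)} Take $\Lambda=\pi Nb$. Then $4\Lambda t=a$ is a period of $S$, so $G$ commutes with $S$ by~\eqref{eq:G}. Lemma~\ref{lem:polygon} gives the claim.

\textbf{(ii)} Suppose that $S$ has locally bounded variation, and take $\Lambda=\pi N$. Since $G$ is continuous, \eqref{eq:G} shows that the exterior angle $\vartheta(\cdot)$ of $\g(\cdot,t)$ is invariant under the shift by the irrational number $4\pi Nt$. It is also $1$-periodic and summable over a period, so it vanishes identically. Thus $\g(\cdot,t)\in\cC$, and its product $\prod\cos(\vartheta(x)/2)$ equals $1$. For $\g^0$ this product is less than $1$, contrary to Theorem~\ref{th:main}(iv).
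\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:regular}]
We place the corners of $\g^0$ at $N^{-1}\bZ$. The smooth flow commutes with rotations and with shifts of $x$, hence so does its extension. Therefore the symmetry of the regular polygon persists:
\begin{equation}\label{eq:R}
  S(x+1/N)=R\,S(x)R^{-1}\qquad\text{with a constant }R\in SU(2).
\end{equation}
First take $\Lambda=\pi Nb$, so that $4\Lambda t=a/N$. By~\eqref{eq:G} and~\eqref{eq:R}, the function $GR^{-a}$ satisfies the assumptions of Lemma~\ref{lem:polygon}. Hence $S$ equals a constant $S_j$ on each interval $(x_j,x_{j+1})$, where $x_j=x_0+j/(Nb)$, and there are no cusps. Put $\vartheta_j:=\angle(S_{j-1},S_j)$.

Now take $\Lambda=\pi N$, so that $4\Lambda t=a/(Nb)$. Let $O_j$ be the rotation given by conjugation with $G(x_j)$. By~\eqref{eq:G}, it maps the pair $(S_{j-a-1},S_{j-a})$ to $(S_{j-1},S_j)$. Hence $\vartheta_{j-a}=\vartheta_j$. By~\eqref{eq:R} also $\vartheta_{j+b}=\vartheta_j$. Since $a$ and $b$ are coprime, all $\vartheta_j$ equal one number $\vartheta$. Theorem~\ref{th:main}(iv) gives $\cos^{Nb}(\vartheta/2)=\cos^N(\pi/N)$, which is~\eqref{eq:angle}. In particular $0<\vartheta<\pi$, so every $x_j$ is a corner.

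Let $B_j:=S_{j-1}\wedge S_j/\sin\vartheta$ be the binormal at $x_j$, and let $T_j(\tau)$ denote the rotation about $S_j$ through the angle $\tau$. By definition $B_{j+1}=T_j(\tau_j)B_j$. We have $B_j=O_jB_{j-a}$, and the first equation in~\eqref{eq:G} gives $O_{j+1}=T_j(2\pi/b)\,O_j$. Since $O_jS_{j-a}=S_j$,
\[
  B_{j+1}=T_j(2\pi/b)\,O_j\,T_{j-a}(\tau_{j-a})B_{j-a}=T_j(2\pi/b+\tau_{j-a})B_j .
\]
This is the first relation in~\eqref{eq:torsion}. The second follows from~\eqref{eq:R}.

Finally, for $b=1$ the closed polygon has total curvature $2\pi$. By the equality case of Fenchel's theorem~\cite{Mil} it is planar and convex. Having equal sides and equal angles, it is regular.
\end{proof}

\end{document}
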